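\documentclass{amsart}
\usepackage{amssymb, amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Aut}{Aut}

\title[Forms over two-dimensional local rings]
{Zeros of forms over two-dimensional local rings of large characteristic}
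\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each $d$ and all but finitely many primes $p$, we prove that every form of degree $d$ in more than $d^{3}$ variables over any finite extension of $\F_{p}((x,y))$ has a nontrivial zero. We also give the corresponding bounds for other residue fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Aim of the paper}

A field is $C_{i}$ if every form of degree $d$ in more than $d^{i}$ variables over it has a nontrivial zero. Algebraically closed fields are $C_{0}$ and finite fields are $C_{1}$. If $k$ is $C_{i}$, then $k(x)$ and $k((x))$ are $C_{i+1}$, by work of Tsen, Lang, Nagata and Greenberg (\cite{Lan52}, \cite{Gre66}). It is an old question whether the fraction field $k((x,y))$ of $k[[x,y]]$ is $C_{i+2}$, and in particular whether $\F_{q}((x,y))$ is $C_{3}$. Diagonal forms can be treated by Weierstrass preparation, as in Choi--Dai--Lam--Reznick \cite{CDLR82}. Quadratic forms over two-dimensional henselian domains are treated by Colliot-Th\'el\`ene--Ojanguren--Parimala \cite{CTOP02} and Hu \cite{Hu13}. For arbitrary forms, Brauer's reduction to the diagonal case \cite{Bra45} needs a number of variables that is far from polynomial in $d$.

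In this paper we prove the expected bound $d^{3}$ for arbitrary forms over $\F_{q}((x,y))$, apart from finitely many characteristics for each $d$. The statement thus has the same shape as the theorem of Ax and Kochen \cite{AK65} on $p$-adic fields. We put no condition on the singularities of the form, on its coefficients or on $q$, and the exceptional set of primes is the same for all finite extensions of the field.

This falls short of the full question in two ways. We do not prove that $\F_{q}((x,y))$ is $C_{3}$ for any fixed $q$, and we do not compute the exceptional primes. Rings of mixed characteristic are not covered by the main theorem.

\subsection{Notation}

We say that a field of characteristic $p>0$ has \emph{dimension $i$} if it has transcendence degree $i$ over an algebraically closed field, or transcendence degree $i-1$ over $\F_{p}$. This property is preserved by finite extensions.

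Rational connectedness and separable rational connectedness are meant over an algebraic closure, and they include geometric irreducibility. A point has both properties. A field is \emph{large} if the rational points of every smooth irreducible variety over it are either absent or Zariski dense. A field with a nontrivial henselian valuation is large (\cite{Pop96}).

\subsection{Main theorems}

\begin{Thm} \label{main}
For all $d,r \ge 1$ and $i \ge 0$ there is a number $p_{0}(d,r,i)$ with the following property. Let $A$ be a two-dimensional excellent henselian local domain of characteristic $p>p_{0}(d,r,i)$ whose residue field has dimension $i$. Then any $r$ forms of degree $d$ in more than $r d^{i+2}$ variables over $\Frac A$ have a nontrivial common zero.
\end{Thm}

For one form, the bound is $d^{2}$ if the residue field is algebraically closed and $d^{3}$ if it is finite. It cannot be lowered in general. For example, if $N$ is the norm form of $\F_{q^{d}}/\F_{q}$, then $\sum_{0 \le a,b<d} x^{a}y^{b}N(X_{ab})$ is anisotropic over $\F_{q}((x,y))$.

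The theorem is deduced from the next two results. The first replaces a singular variety of low degree by a smooth rationally connected one without losing rational points.

\begin{Thm} \label{geometric}
Let $R$ be an integral domain smooth over $\Z$, with fraction field $L$. Let $j \ge 1$, and let $X \subset \PP^{n-1}_{L}$ be defined by $r$ forms of degree $d$, where $n>rd^{j+1}$. Then there are a smooth projective rationally connected $L$-variety $Y$ and a morphism $Y \to X$ with the following property. For every projective $R$-scheme $\mathcal{Y}$ with generic fiber $Y$ and every homomorphism from $R$ to a field $E$ of positive characteristic and dimension $j+1$, we have $\mathcal{Y}(E) \ne \emptyset$.
\end{Thm}

The second is a two-dimensional analogue of Greenberg's approximation theorem. It holds in every characteristic.

\begin{Thm} \label{approx}
Let $A$ be a complete normal two-dimensional local domain with fraction field $K$, and let $\pi \ne 0$ be a non-unit of $A$. Let $g_{1},g_{2},\dots \in A[X_{0},\dots,X_{m}]$ be finitely many forms defining a smooth scheme $Y \subset \PP^{m}_{A[1/\pi]}$ with separably rationally connected fibers. Then there is an integer $N$ with the following property. If some nonzero $s \in A^{m+1}$ satisfies
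\[
g_{a}(s) \in \pi^{N}(s_{0},\dots,s_{m})^{\deg g_{a}} \quad \text{for all } a,
\]
then $Y(K) \ne \emptyset$.
\end{Thm}

\subsection{Ideas of proof}

By Weierstrass division, the coefficients of a form over $k((x,y))$ can be approximated by elements algebraic over $k((x))(y)$, where the theorems of Tsen and Lang give a zero. The problem is to deform this zero back. Theorem \ref{approx} does so on a smooth separably rationally connected variety. We therefore arrange, by Theorem \ref{geometric} and an extension of it to Laurent series fields, that the zero comes from such a variety.

Koll\'ar \cite{Kol07} and Hogadi--Xu \cite{HX09} find geometrically irreducible and rationally connected subvarieties in degenerate Fano hypersurfaces by using log canonical centers. Rational connectedness alone gives points only over fields of dimension one. For higher dimension we apply log canonical thresholds to spaces of polynomial maps $\Aff^{j} \to \Aff^{n}$ and let the degrees grow. This gives an invariant $\lambda_{j}$ (Section \ref{sec:thresholds}). The variety $Y$ is a resolution of a minimal center for $\lambda_{j}$ (Section \ref{sec:center}).

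The idea of seeking rationally connected varieties in spaces of sections is due to de Jong, He and Starr \cite{dJHS11}. Our passage to positive characteristic (Section \ref{sec:soluble}), by lifting curves and applying Esnault's theorem \cite{Esn07}, follows Starr and Xu \cite{SX20}.

For Theorem \ref{approx} (Section \ref{sec:approx}), we solve the equations locally on a resolution of $\Spec A$ and patch the solutions, in the framework of Harbater and Hartmann \cite{HH10}. The obstruction to patching is removed by attaching rational curves, as in the smoothing of combs of Koll\'ar, Miyaoka and Mori (\cite[Chapter II.7]{Kol96}). Theorem \ref{main} is proved in Section \ref{sec:main}.

\subsection{Technical difficulties}

Since $\lambda_{j}$ is a limit, its minimal center is not given as a log canonical center of any one pair, and subadjunction does not show that it is rationally connected. We prove this with multiplier ideals and a non-archimedean Schwarz lemma.

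In Theorem \ref{approx} we have no control over the ideal $(s_{0},\dots,s_{m})$, and hence none over the resolution on which we patch. All estimates must be uniform in the divisorial valuations of $K$. Proposition \ref{uniform} supplies this uniformity.

\section{Thresholds of spaces of polynomial maps} \label{sec:thresholds}

All fields in this section have characteristic zero.

\subsection{Weighted ideals}

An ideal of $L[x_{1},\dots,x_{n}]$ is \emph{pure of degree $e$} if it is nonzero and generated by forms of degree $e \ge 1$. A \emph{weighted ideal} is a nonempty formal product $\fa=\prod I_{a}^{c_{a}}$ of pure ideals with $c_{a} \in \Q_{>0}$. Put $\deg \fa=\sum c_{a}\deg I_{a}$. Orders along valuations and arcs extend to weighted ideals by linearity.

Write $A(G)$ for the log discrepancy of a prime divisor $G$ over $\Aff^{n}$. The log canonical threshold $\lct(\fa)$ is the minimum of $A(G)/\ord_{G}\fa$. It is invariant under field extension. By homogeneity it equals the local threshold $\lct_{0}(\fa)$ at the origin, whose ideal we denote by $\fm$. We use Nadel vanishing and the following facts.

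\begin{enumerate}
\item[(L1)] Local thresholds are lower semicontinuous in families and do not increase under restriction to a linear subspace. For an ideal $\fb$ we have $\lct_{0}(\fb+\fm^{k}) \le \lct_{0}(\fb)+n/k$. See \cite[Section 9.5]{Laz04}.
\item[(L2)] An irreducible closed cylinder $\mathcal{C}$ in the arc space, with generic arc $\gamma$, satisfies $\codim \mathcal{C} \ge \lct(\fa)\ord_{\gamma}\fa$. The arcs transversal to $G$ at a general point give such a cylinder, with codimension $A(G)$ and $\ord_{\gamma}=\ord_{G}$. If $\lct_{z}(\fa)<c$, then for arbitrarily large $m$ the arcs centered at $z$ with $\ord \fa \ge m$ have codimension less than $cm$. See \cite{Mus02}, \cite{ELM04}.
\item[(L3)] Multiplier ideals satisfy $\mathcal{J}(\fa^{c}(J_{1}+J_{2})^{b})=\sum_{b_{1}+b_{2}=b}\mathcal{J}(\fa^{c}J_{1}^{b_{1}}J_{2}^{b_{2}})$. This is the summation formula of Musta\c{t}\u{a} and Takagi, in the form given in \cite{JM08}.
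\end{enumerate}

We also need the existence of Koll\'ar components over a field that is not algebraically closed.

\begin{Prop} \label{component}
Let $\fa$ be a weighted ideal over $L$ and let $\eta>0$. There is a smooth projective rationally connected divisor $G$ over $\Aff^{n}_{L}$, centered at the origin, with $A(G) \le (1+\eta)\lct(\fa)\ord_{G}\fa$.
\end{Prop}

\begin{proof}
We may assume that $n \ge 2$ and, after taking a power, that $\fa$ is an ideal. By (L1), the ideal $\fb=\fa+\fm^{k}$ has $\lct(\fb) \le (1+\eta)\lct(\fa)$ for large $k$. It suffices to find $G$ computing $\lct(\fb)$.

Take a log resolution of $\fb$ over $L$ by blowing up smooth centers over the origin. Let $G_{a}$ be its exceptional prime divisors, which are smooth. Choose $b_{a}>0$ such that $-\sum b_{a}G_{a}$ is relatively very ample and the numbers $b_{a}/A(G_{a})$ are distinct. Let $\mathfrak{d}$ be the corresponding ideal. For small $\delta>0$, exactly one $G=G_{a}$ computes $\lct(\fb\mathfrak{d}^{\delta})$, and it also computes $\lct(\fb)$.

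By the Koll\'ar--Shokurov connectedness theorem, $G$ is geometrically connected. It is therefore the only log canonical place over $\overline{L}$. It can then be extracted as a klt log Fano variety (see the proof of \cite[Lemma 1]{Xu14}), so it is rationally connected by \cite{Zha06}.
\end{proof}

\subsection{Expansion along a curve}

Let $C$ be a smooth projective geometrically connected curve of genus $g_{C}$ over $F$, and put $E=F(C)$. Let $M \ne 0$ be a finite-dimensional $F$-subspace of $E$ with basis $(m_{a})$. We regard $M^{n}$ as an affine space over $F$, with general point $\sum m_{a}x_{a}$, where each $x_{a}$ is an $n$-tuple of variables.

For a form $g$ over $E$, expand $g(\sum m_{a}x_{a})$ in an $F$-basis of $E$. We call the coefficients the \emph{components} of $g$. For a pure ideal $I$ over $E$, let $I^{M}$ be generated by the components of its generators. It is pure of the same degree. This defines $\fa^{M}$ for a weighted ideal $\fa$. For any $F'/F$, an $F'[[\eps]]$-point $\gamma$ of $M^{n}$ is also an element of $F'(C)[[\eps]]^{n}$, and
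\begin{equation} \label{orders}
\ord_{\gamma}\fa^{M}=\ord_{\gamma}\fa.
\end{equation}

For $\fa$ over any field $L$, we write $\fa^{[h]}$ for the case where $M \subset L(t)$ is the space of polynomials of degree at most $h$. Thus $I^{[h]}$ is generated by the coefficients in $t$ of $g(x_{0}+x_{1}t+\dots+x_{h}t^{h})$ for $g \in I$. Note that $(\fa^{[h]})^{M}=(\fa^{M})^{[h]}$.

In the next two propositions, $\fa$ is a weighted ideal over $E$, and $M=H^{0}(C,\cO(D))$ for a divisor $D$ of degree $h>2g_{C}$.

\begin{Prop} \label{lower}
We have $\lct(\fa^{M}) \ge \lct(\fa^{[h-2g_{C}]})$.
\end{Prop}

\begin{proof}
Put $h'=h-2g_{C}$ and extend scalars from $F$ to $\overline{E}$. Let $t$ be a parameter at the point of $C(\overline{E})$ given by the generic point of $C$. Every element of $E$ has a Taylor expansion there, whose constant term is that element.

By Riemann--Roch there are $m_{0},\dots,m_{h'} \in M \otimes \overline{E}$ with $m_{a} \equiv t^{a} \bmod t^{h'+1}$. Restrict $\fa^{M}$ to the subspace of points $\sum m_{a}x_{a}$. If $I$ is a factor of $\fa$ and $g$ is a generator of $I$, then the restriction of $I^{M}$ contains the coefficient of $t^{b}$ in $g(\sum m_{a}x_{a})$ for each $b$. Give $x_{a}$ weight $a$. This coefficient is the coefficient of $t^{b}$ in $g(\sum t^{a}x_{a})$, with $g$ now constant, plus terms of weight less than $b$. Scaling by these weights therefore degenerates a subideal of the restriction of $I^{M}$ to $I^{[h']}$, for all factors at once. Now apply (L1).
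\end{proof}

\begin{Prop} \label{upper}
For every $h_{0} \ge 1$, we have $\limsup_{h \to \infty}\lct(\fa^{M})/h \le \lct(\fa^{[h_{0}]})/h_{0}$.
\end{Prop}

\begin{proof}
Write $\fa=\prod I_{a}^{c_{a}}$. Apply Proposition \ref{component} to $\fa^{[h_{0}]}$ over $E$, and put $w_{a}=\ord_{G}I_{a}^{[h_{0}]}$. Fix a large $m$. Truncating the cylinder of $G$ modulo $\eps^{m}$ gives a rationally connected $E$-variety $W$ of dimension $nm(h_{0}+1)-A(G)$. Its points are polynomial maps $x(t)$ of degree at most $h_{0}$ to the space $\Aff^{nm}$ of arcs modulo $\eps^{m}$.

Let $V \subset \Aff^{nm}$ be the closed cone swept out by the multiples of the values $x(t)$. On $V$ we have $\ord I_{a} \ge w_{a}$. Let $P$ be a projective resolution of $\PP(V)$. It is dominated by $W \times \Aff^{1}$, so it is rationally connected.

A general geometric point of $W$ has the form $u(t)\varphi(t)$, where $\varphi \colon \PP^{1} \to \PP(V)$ has some degree $e$ and $u$ is a scalar polynomial of degree at most $h_{0}-e$. The maps $\varphi$ form a covering family, so the general one lifts to a free curve on $P$ (possibly constant). Let $\kappa$ be its anticanonical degree. Then $\dim W \le (h_{0}-e+1)+\kappa+\dim P$. Since $\dim P<nm$, we get
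\begin{equation} \label{count}
\kappa+h_{0}-e \ge nmh_{0}-A(G).
\end{equation}

Extend scalars to $\overline{F}$. Choose a smooth projective model $\mathcal{P} \to C$ of $P$ with a morphism to $\PP^{nm-1}$, and write $T$ for its relative tangent sheaf. A dense open subset of $\mathcal{P}$ is covered by free curves in smooth fibers with invariants $e$ and $\kappa$. By \cite{GHS03} and \cite[IV.6.10]{Kol96}, there is a section $\sigma$ meeting this subset with $H^{1}(C,\sigma^{*}T)=0$.

Attach $k$ of these curves to $\sigma$ in distinct fibers. On the resulting comb, $T$ still has no $H^{1}$. Hence the comb deforms to a section $\sigma'$ with $\deg \sigma'^{*}\cO(1)=ke+O(1)$, moving in a family of dimension at least $k\kappa-O(1)$. Here the constants do not depend on $k$.

Take $k=\lfloor (h-c)/h_{0} \rfloor$ with $c$ a large constant. Each $\sigma'$, together with a nonzero section of $\cO(D) \otimes \sigma'^{*}\cO(-1)$, gives a point of $M^{nm}$ with values in $V$, and this point determines both. By \eqref{count}, these points form a set of dimension at least
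\[
k\kappa+h-ke-O(1) \ge h\bigl(nm-A(G)/h_{0}\bigr)-O(1).
\]
Thus the arcs of $M^{n}$ with $\ord I_{a}^{M} \ge w_{a}$ for all $a$ have codimension at most $hA(G)/h_{0}+O(1)$. By (L2), the upper limit in the statement is at most $(1+\eta)\lct(\fa^{[h_{0}]})/h_{0}$. Finally, $\eta$ is arbitrary.
\end{proof}

\subsection{Higher thresholds}

For $\bh=(h_{1},\dots,h_{j}) \in \Z_{>0}^{j}$, put $|\bh|=h_{1}\cdots h_{j}$ and $\fa^{[\bh]}=\fa^{[h_{1}]\cdots[h_{j}]}$. This is a weighted ideal on the space $\Aff^{[\bh]}$ of polynomial maps $\Aff^{j} \to \Aff^{n}$ of multidegree at most $\bh$.

\begin{Def}
We set $\lambda_{0}=\lct$ and $\lambda_{j}(\fa)=\inf_{\bh}\lct(\fa^{[\bh]})/|\bh|$.
\end{Def}

\begin{Prop} \label{limit} \mbox{}
\begin{enumerate}
\item We have $\lambda_{j}(\fa)>0$. If $I$ is generated by $r$ forms of degree $d$, then $\lambda_{j}(I) \le rd^{j}$.
\item With $\fa$, $M$ and $h$ as above, $\lambda_{j}(\fa^{M})/h$ tends to $\lambda_{j+1}(\fa)$ as $h \to \infty$.
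\item Let $j \ge 1$. Given $\eta>0$ and finitely many weighted ideals $\fa$, there is an $\bh$ with $h_{j}$ arbitrarily large such that $\lct(\fa^{[\bh]})<(\lambda_{j}(\fa)+\eta)|\bh|$ for all of them.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) The values of a polynomial of degree at most $h$ at $h+1$ points are independent coordinates. So (L2) gives $\lct(\fa^{[h]}) \ge (h+1)\lct(\fa)$, and hence $\lambda_{j} \ge \lct$. The threshold of $I^{[\bh]}$ is at most its number of generators, which is at most $r\prod(dh_{a}+1)$.

(2) Proposition \ref{lower}, applied to every $\fa^{[\bh]}$, gives $\lambda_{j}(\fa^{M}) \ge (h-2g_{C})\lambda_{j+1}(\fa)$. Proposition \ref{upper}, applied to one $\fa^{[\bh]}$, bounds the upper limit by $\lct(\fa^{[\bh][h_{0}]})/(|\bh|h_{0})$. Take the infimum over $\bh$ and $h_{0}$.

(3) By (2) for $\PP^{1}$, every large $h_{j}$ satisfies $\lambda_{j-1}(\fa^{[h_{j}]})<(\lambda_{j}(\fa)+\eta)h_{j}$ for all the given $\fa$. Continue by induction on $j$.
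\end{proof}

\section{Soluble varieties and their specializations} \label{sec:soluble}

\subsection{Soluble varieties}

Fields in this subsection have characteristic zero.

\begin{Def}
A \emph{test of level $j \ge 0$} over $L$ consists of weighted ideals $\fa,\fc_{1},\dots,\fc_{s}$ on some $\Aff^{n}_{L}$ and real numbers $\theta_{a}>\lambda_{j}(\fa)/\lambda_{j}(\fc_{a})$. A \emph{solution} over an extension $E/L$ is an arc $\gamma \in \eps E[[\eps]]^{n}$ with
\[
\ord_{\gamma}\fc_{a}<\theta_{a}\ord_{\gamma}\fa<\infty \quad \text{for all } a.
\]
A projective $L$-scheme $V$ is \emph{$j$-soluble} if there is a test of level $j$ over $L$ such that $V(E) \ne \emptyset$ whenever the test has a solution over $E$. It is \emph{$(-1)$-soluble} if it is nonempty.
\end{Def}

Solubility is preserved by field extension.

\begin{Prop} \label{finite}
For each test there is an $L$-scheme $W$ of finite type such that the test has a solution over $E$ if and only if $W(E) \ne \emptyset$. Every $j$-soluble scheme comes from a $j$-soluble scheme over a finitely generated subfield.
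\end{Prop}

\begin{proof}
Take a log resolution of $\fm$ and all the ideals in the test. The orders of these ideals along an arc are linear functions of its contact orders with the boundary components through its center. At an $E$-point of an open stratum, all positive contact orders occur. So we may take for $W$ a union of open strata over the origin.

By noetherian induction, the implication from $W(E) \ne \emptyset$ to $V(E) \ne \emptyset$ for all $E$ amounts to a finite stratification of $W$ with morphisms from the strata to $V$. These data descend to a finitely generated field.
\end{proof}

For $V \subset \PP^{m}$ over $F(C)$ and $M \subset F(C)$, let $V^{M} \subset \PP(M^{m+1})$ be defined by the components of the equations of $V$. Its $F'$-points are given by the nonzero vectors in $(F' \otimes M)^{m+1}$ that represent points of $V(F'(C))$. Every point of $V(F'(C))$ is so represented when $M$ is large enough.

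\begin{Prop} \label{step} \mbox{}
\begin{enumerate}
\item A $0$-soluble scheme receives a morphism from a smooth projective rationally connected variety.
\item If $V$ is $j$-soluble over $F(C)$ with $j \ge 0$, then $V^{M}$ is $(j-1)$-soluble over $F$ for some $M$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) Take $G$ as in Proposition \ref{component}. Then
\[
\lct(\fc_{a})\ord_{G}\fc_{a} \le A(G) \le (1+\eta)\lct(\fa)\ord_{G}\fa.
\]
For small $\eta$, an arc transversal to $G$ at its generic point is thus a solution over $L(G)$. Resolve the resulting rational map from $G$ to $V$.

(2) For $j=0$ this follows from (1) and \cite{GHS03}. Let $j \ge 1$. By Proposition \ref{limit} (2), the data $\fa^{M},\fc_{a}^{M},\theta_{a}$ form a test of level $j-1$ over $F$ for a suitable $M$. By \eqref{orders}, a solution over $F'$ is a solution of the original test over $F'(C)$. It therefore gives a point of $V(F'(C))$.

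Let $W$ belong to the new test as in Proposition \ref{finite}. The point obtained at a generic point of $W$ spreads out to a morphism from an open subset of $W_{\mathrm{red}}$ to some $V^{M'}$. By noetherian induction, one $M'$ works for all points of $W$. Then $V^{M'}$ is $(j-1)$-soluble.
\end{proof}

\subsection{Specialization to positive characteristic}

\begin{Def}
A field $F$ of characteristic $p>0$ is \emph{of type $j$} if $\mathcal{V}(F) \ne \emptyset$ for every integral domain $R$ smooth over $\Z$, every projective $R$-scheme $\mathcal{V}$ with $j$-soluble generic fiber, and every homomorphism $R \to F$.
\end{Def}

Algebraically closed fields are of type $-1$. Directed unions of fields of type $j$ are of type $j$.

\begin{Prop} \label{type} \mbox{}
\begin{enumerate}
\item Finite fields are of type $0$.
\item If $F$ is of type $j-1$, then every finitely generated regular extension $E/F$ of transcendence degree one is of type $j$.
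\item If $F$ is of type $j-1$, then $F((x))$ is of type $j$.
\item A field of dimension $i$ is of type $i-1$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) Lift $R \to \F_{q}$ to an injection $R \to W(\F_{q})$ by giving \'etale coordinates algebraically independent values. By Proposition \ref{step} (1), the generic fiber of $\mathcal{V}_{W(\F_{q})}$ receives a morphism from a smooth projective rationally connected variety. Closing up the graph gives a projective flat model of this variety that maps to $\mathcal{V}$.

Esnault's theorem \cite{Esn07} says that if a smooth projective geometrically irreducible variety over a $p$-adic field has $\ell$-adic cohomology supported in codimension at least one in all positive degrees, then every projective flat model has a point over the residue field. This applies to rationally connected varieties, by decomposition of the diagonal.

(2) Let $O$ be a Cohen ring of $F$ and put $F_{1}=O[1/p]$. Write $E$ as a simple separable extension of $F(y)$ and lift its equation to $O[y]_{(p)}$. We get a discrete valuation ring $O_{E}$ with uniformizer $p$ and residue field $E$. Since $F$ is algebraically closed in $E$, the field $O_{E}[1/p]$ is the function field of a geometrically connected curve $C$ over $F_{1}$. After replacing $O_{E}$ by an \'etale local extension with the same residue field, we can lift $R \to E$ to an injection $R \to O_{E}$ as in (1).

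Let $V \subset \PP^{m}$ be the fiber of $\mathcal{V}$ over $F_{1}(C)$, and take $M$ as in Proposition \ref{step} (2). The module $M_{O}=M \cap O_{E}$ is a lattice in $M$, and $M_{O}/p$ injects into $E$. Let $\mathcal{V}'$ be the flat closure of $V^{M}$ in $\PP(M_{O}^{m+1})$.

By N\'eron desingularization \cite[Section 4]{Art69}, the ring $O$ is a directed union of subrings smooth over $\Z$. By Proposition \ref{finite}, the scheme $\mathcal{V}'$ descends to one of them with $(j-1)$-soluble generic fiber. Hence $\mathcal{V}'$ has an $F$-point, which gives a nonzero vector in $E^{m+1}$. The components of the equations of $\mathcal{V}$, taken in bases of lattices $M' \cap O_{E}$, vanish on $\mathcal{V}'$ by flatness. So this vector represents a point of $\mathcal{V}(E)$.

(3) The henselization $F(x)^{h} \subset F((x))$ is of type $j$ by (2). Since $R$ is smooth, a homomorphism $R \to F((x))$ is an $x$-adic limit of homomorphisms $R \to F(x)^{h}$. The points of the corresponding fibers give primitive solutions of the equations of $\mathcal{V}_{F((x))}$ modulo arbitrarily high powers of $x$. Greenberg's theorem \cite{Gre66} gives an exact primitive solution.

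(4) We may assume that the field is finitely generated over a finite or algebraically closed field. A separating transcendence basis then presents it as a tower of extensions as in (2) over such a field.
\end{proof}

\section{The minimal center} \label{sec:center}

In this section we prove the following statement. With Proposition \ref{type} (4), it implies Theorem \ref{geometric}.

\subsection{Traps}

\begin{Prop} \label{center}
Let $L$ be a field of characteristic zero and let $j \ge 1$. Let $X \subset \PP^{n-1}_{L}$ be defined by $r$ forms of degree $d$, where $n>rd^{j+1}$. Then $X$ receives a morphism from a smooth projective rationally connected $j$-soluble variety.
\end{Prop}

If all the forms are zero, a rational point will do, so we exclude this case. Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $L$. Write $\lambda=\lambda_{j}$ and $\Lambda=1/\lambda$.

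For a divisor $G$ over $\Aff^{[\bh]}_{\Omega}$ and a polynomial $g$, let $v_{G}(g)$ be $|\bh|/A(G)$ times the least order along $G$ of a coefficient of $g(x(t_{1},\dots,t_{j}))$. By Gauss's lemma, $v_{G}$ is a valuation on $\Omega[x_{1},\dots,x_{n}]$. By definition,
\begin{equation} \label{sup}
\Lambda(\fc)=\sup_{\bh,G}v_{G}(\fc).
\end{equation}
In particular, $\Lambda$ is convex and nondecreasing in the exponents of $\fc$.

\begin{Def}
A closed cone $Z \subset \Aff^{n}_{L}$ is a \emph{trap} if there are a pure ideal $I$ with zero set $Z$, a weighted ideal $\fa_{0}$, both over $L$, and $\beta \in \Q_{>0}$, such that $\fa=\fa_{0}I^{\beta}$ satisfies
\[
\lambda(\fa)<\lambda(\fa_{0}), \qquad \lambda(\fa)\deg \fa<n.
\]
\end{Def}

The cone over $X$ is a trap. Indeed, take $\fa_{0}=I$ to be generated by the given forms, take $\beta=1$, and use Proposition \ref{limit} (1).

The origin is not a trap. If $I$ has zero set $\{0\}$, then so has $I^{[\bh]}$. Blowing up the origin of $\Aff^{[\bh]}$, whose dimension exceeds $n|\bh|$, then gives $\lambda(\fa) \ge \min(\lambda(\fa_{0}),n/\deg \fa)$.

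For the rest of the section, fix a minimal trap $Z$ inside the cone over $X$, with its data $I,\fa_{0},\beta,\fa$. Fix $\sigma \in \Q_{>0}$ with $\lambda(\fa)(\deg \fa+\sigma)<n$. If $J$ is a pure ideal over $L$ whose zero set is a proper subset of $Z$, then minimality gives
\begin{equation} \label{minimal}
\Lambda(\fa J^{\sigma/\deg J})=\Lambda(\fa).
\end{equation}

Call the zero set of a pure ideal $J$ over $\Omega$ \emph{attracting} if $\Lambda(\fa J^{b})>\Lambda(\fa)$ for all $b>0$. By \eqref{sup} and the Nullstellensatz, this depends only on the zero set.

\begin{Prop} \label{attracting}
No proper closed subcone of $Z_{\Omega}$ is attracting, and $Z_{\Omega}$ is irreducible.
\end{Prop}

\begin{proof}
The cone $Z_{\Omega}$ is attracting by convexity, since $\Lambda(\fa_{0})<\Lambda(\fa)$.

We claim that the intersection of two attracting cones is attracting. Let $J_{1},J_{2}$ be pure ideals of the same degree defining them, and let $b>0$. By Proposition \ref{limit} (3), there are $\bh$ and $c<\lambda(\fa)|\bh|$ such that both $(\fa J_{1}^{b})^{[\bh]}$ and $(\fa J_{2}^{b})^{[\bh]}$ have threshold less than $c$. Expand the multiplier ideal of $(\fa(J_{1}+J_{2})^{2b})^{[\bh]}$ with coefficient $c$ by (L3). In each term one of the two exponents is at least $bc$, so each term vanishes at the origin. Hence $\lambda(\fa(J_{1}+J_{2})^{2b})<\lambda(\fa)$, which proves the claim.

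There is thus a smallest attracting cone. It is stable under $\Aut(\Omega/L)$, hence defined over $L$, hence equal to $Z_{\Omega}$ by \eqref{minimal}. Finally, the union of two cones that are not attracting is not attracting, by convexity. So $Z_{\Omega}$ is irreducible.
\end{proof}

\subsection{The threshold at a generic point}

Fix $z \in Z(\Omega)$ generic over $\overline{L}$. We regard it as a constant map, and so as a nonzero point of $\Aff^{[\bh]}$.

\begin{Prop} \label{generic}
For every $\eta>0$ there is an $\bh$ with $h_{j}$ arbitrarily large such that $\lct_{z}(\fa^{[\bh]}) \le (\lambda(\fa)+\eta)|\bh|$.
\end{Prop}

\begin{proof}
By Proposition \ref{limit} (3), choose a sequence of $\bh$ with $h_{j} \to \infty$ and $\lct(\fa^{[\bh]})/|\bh| \to \lambda(\fa)$. Let $G$ compute $\lct(\fa^{[\bh]})$ and put $v=v_{G}$. Then $v(\fa) \to \Lambda(\fa)$. Since $v(\fa_{0}) \le \Lambda(\fa_{0})$, the numbers $v(I)$ are eventually bounded away from zero. Put $c=(\lambda(\fa)+\eta)|\bh|$, and suppose that $\lct_{z}(\fa^{[\bh]})>c$ for all large members of the sequence.

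The multiplier ideal $\mathcal{J}$ of $\fa^{[\bh]}$ with coefficient $c$ is then trivial at $z$. Put $k=\lceil c\deg \fa \rceil$. By Nadel vanishing and Castelnuovo--Mumford regularity, the corresponding multiplier ideal on $\PP(\Aff^{[\bh]})$ is globally generated after twisting by $\cO(k)$. So it has a section $\Phi$ of degree $k$ over $L$ with $\Phi(z) \ne 0$. We have $\Phi \in \mathcal{J}$: the only further condition comes from the blow-up of the origin, and it holds because $k \ge c\deg \fa$.

The ideal $\mathcal{J}$ is stable under scalings and translations of $t_{1},\dots,t_{j}$. The part of $\Phi$ invariant under scalings has the form $g(x(0))$, where $g$ is a form of degree $k$ on $\Aff^{n}$ with $g(z)=\Phi(z) \ne 0$. Thus $g(x(0)) \in \mathcal{J}$. By translation, $g(x(a)) \in \mathcal{J}$ for all $a \in L^{j}$, so $(g)^{[\bh]} \subset \mathcal{J}$. Evaluating along $G$ gives
\[
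v(g)/|\bh|+1>(\lambda(\fa)+\eta)\,v(\fa).
\]
The right side tends to $1+\eta\Lambda(\fa)$, and $k=O(|\bh|)$. So $v(g)/k$ is eventually bounded away from zero.

The same then holds for $v(J)/\deg J$, where $J=(g^{\deg I})+I^{k}$. But the zero set of $J$ is a proper subset of $Z$. So \eqref{sup} and \eqref{minimal} give $\sigma v(J)/\deg J \le \Lambda(\fa)-v(\fa)$, which tends to zero. This is a contradiction.
\end{proof}

\subsection{A Schwarz lemma}

Let $B \subset \PP^{N}_{\Omega}$ be defined by forms $P_{a}$. Assume that $b=(1:0:\dots:0)$ lies on $B$ but on no rational curve in $B$. Let $\cO \supset \Omega$ be the valuation ring of an algebraically closed field with value group $\Q$. The order of a polynomial over $\cO$ is the least order of a coefficient.

\begin{Prop} \label{schwarz}
Let $\delta>0$, $0<\tau<1$ and $H \ge 1$. Let $Q_{0},\dots,Q_{N} \in \cO[s]$ have degree at most $H$. Assume that:
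\begin{enumerate}
\item $\ord P_{a}(Q_{0},\dots,Q_{N}) \ge \delta \deg P_{a}$ for all $a$;
\item the coefficient of $s^{H}$ in $Q_{0}$ is a unit, and $\ord Q_{l}>0$ for $l \ge 1$;
\item for $l \ge 1$ and $k>(1-\tau)H$, the coefficient of $s^{k}$ in $Q_{l}$ has order at least $\tau\delta$.
\end{enumerate}
Then $\ord Q_{l} \ge \tau\delta$ for all $l \ge 1$.
\end{Prop}

\begin{proof}
For $\alpha \in \cO$ and $\rho \ge 0$, let $u_{l}(\rho)$ be the Gauss valuation of $Q_{l}$ on the disc $\ord(s-\alpha) \ge \rho$. For $Q_{l} \ne 0$, let $n_{l}(\rho)$ be the number of zeros in this disc, counted with multiplicity. Then
\[
u_{l}(\rho)=\ord Q_{l}+\int_{0}^{\rho}n_{l}(\rho')\,d\rho'.
\]

We first show that $u_{l}(\rho)>u_{0}(\rho)$ for all $l \ge 1$ as long as $u_{0}(\rho)<\delta$. This holds at $\rho=0$ by (2). Suppose that it first fails at $\rho$, which is rational. Rescale this disc to the unit disc, divide all $Q_{l}$ by an element of order $u_{0}(\rho)$, and reduce. The resulting polynomials $\overline{Q}_{l}$ define a map $\PP^{1} \to \PP^{N}$ over the residue field. It lands in $B$ by (1). The strict inequalities just before $\rho$ show that $\deg \overline{Q}_{l}<\deg \overline{Q}_{0}$ for $l \ge 1$, so $\infty$ maps to $b$. Some $\overline{Q}_{l}$ with $l \ge 1$ is nonzero, so the map is not constant. This contradicts the assumption on $b$.

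Now suppose that $\ord Q_{l}<\tau\delta$ for some $l \ge 1$. By (3), the polynomial $Q_{l}$ has at most $(1-\tau)H$ zeros in $\cO$, while $Q_{0}$ has $H$. If a closed disc satisfies $n_{0}>0$ and $n_{l} \le (1-\tau)n_{0}$, then so does one of its maximal open subdiscs. There are only finitely many zeros. So, descending step by step, we find a zero $\alpha$ of $Q_{0}$ for which $n_{l}(\rho) \le (1-\tau)n_{0}(\rho)$ for all $\rho$.

For this $\alpha$, the function $u_{l}-(1-\tau)u_{0}$ is nonincreasing, and $u_{0}$ increases from $0$ to $\infty$. At the point where $u_{0}=\delta$ we have $u_{l} \ge \delta$, by the first part and continuity. Hence $\ord Q_{l} \ge \tau\delta$, a contradiction.
\end{proof}

\subsection{Rational connectedness and solubility}

\begin{Prop} \label{rc}
The variety $\PP(Z)$ is rationally connected.
\end{Prop}

\begin{proof}
Suppose not. By \cite[Corollary 1.4]{GHS03}, there is a dominant rational map from $\PP(Z)$ to a non-uniruled variety $B \subset \PP^{N}$ of positive dimension over $\overline{L}$. The image $b$ of $z$ is generic, so it lies on no rational curve in $B_{\Omega}$. Choose coordinates over $\Omega$ with $b=(1:0:\dots:0)$. The map is given by forms $q_{0},\dots,q_{N}$ of some degree $e \ge 1$, with $q_{0}(z) \ne 0$ and $q_{l}(z)=0$ for $l \ge 1$.

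Let $J$ be a pure ideal with zero set $Z_{\Omega} \cap \{q_{1}=\dots=q_{N}=0\}$. This is a proper subcone of $Z_{\Omega}$. We show that it is attracting, contrary to Proposition \ref{attracting}.

Fix $\lambda'$ with $\lambda(\fa)<\lambda'<\lambda(\fa_{0})$, and put $\delta_{0}=(1-\lambda'/\lambda(\fa_{0}))/\beta$. Let $P_{a}$ be forms defining $B$. By the Nullstellensatz, there are $\delta,c_{1}>0$ such that every nonnegative valuation $v$ of $\Omega[x_{1},\dots,x_{n}]$ with $v(I) \ge \delta_{0}$ has the following two properties. First, $v(P_{a}(q)) \ge \delta \deg P_{a}$ for all $a$. Second, if $0<\tau<1$ and $v(q_{l}) \ge \tau\delta$ for all $l \ge 1$, then $v(J) \ge c_{1}\tau$.

Let $\tau>0$ be small. By Proposition \ref{generic} and (L2), there are $\bh$ and $m$ with $\tau eh_{j} \ge 1$ and $\tau\delta m \ge 1$ such that the arcs of $\Aff^{[\bh]}_{\Omega}$ centered at $z$ with $\ord \fa^{[\bh]} \ge m$ have a component of codimension at most $(\lambda(\fa)+\tau^{2})|\bh|m$. This component is stable under scaling $\eps$, so it contains the constant arc at $z$.

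On this component, require that for all $l \ge 1$ and $k<\tau eh_{j}$ the coefficient of $t_{j}^{k}$ in $q_{l}(x)$ vanish modulo $\eps^{\lceil \tau\delta m \rceil}$. The constant arc satisfies these equations. Their number is at most
\[
N\lceil \tau eh_{j} \rceil \lceil \tau\delta m \rceil \prod_{a<j}(eh_{a}+1) \le 4N\delta(e+1)^{j}\tau^{2}|\bh|m.
\]
We obtain an irreducible closed cylinder $\mathcal{C}$ with
\[
\codim \mathcal{C} \le (\lambda(\fa)+c_{2}\tau^{2})|\bh|m,
\]
where $c_{2}$ does not depend on $\tau$. We may assume that $\lambda(\fa)+c_{2}\tau^{2} \le \lambda'$.

The generic arc of $\mathcal{C}$ is an element $x \in \Omega'[[\eps]][t_{1},\dots,t_{j}]^{n}$ for some field $\Omega' \supset \Omega$. Put $v(g)=\ord_{\eps}g(x)/m$. Then $v(\fa) \ge 1$, while $v(\fa_{0}) \le \lambda'/\lambda(\fa_{0})$ by (L2). Hence $v(I) \ge \delta_{0}$.

Apply Proposition \ref{schwarz} over an algebraic closure of $\Omega'(t_{1},\dots,t_{j-1})((\eps))$, with valuation $\ord_{\eps}/m$, to
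\[
H=eh_{j}, \qquad Q_{l}=s^{H}q_{l}\bigl(x(t_{1},\dots,t_{j-1},1/s)\bigr).
\]
Condition (1) holds by the choice of $\delta$. Condition (2) holds because $x \equiv z \bmod \eps$. Condition (3) is what we imposed. So $v(q_{l}) \ge \tau\delta$ for $l \ge 1$, and hence $v(J) \ge c_{1}\tau$. For any $b'>0$, (L2) now gives
\[
\lambda(\fa J^{b'}) \le \frac{\lambda(\fa)+c_{2}\tau^{2}}{1+b'c_{1}\tau}.
\]
This is less than $\lambda(\fa)$ when $\tau$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{center}]
Let $Y \to \PP(Z) \subset X$ be a projective resolution that is an isomorphism over the smooth locus. By Proposition \ref{rc}, it remains to show that $Y$ is $j$-soluble.

Let $c=\codim Z$. Choose forms $f_{1},\dots,f_{c}$ over $L$ vanishing on $Z$, with a $c \times c$ Jacobian minor $\Delta$ not vanishing on $Z$. Choose a form $g$ of positive degree that is divisible by $\Delta$, vanishes on the other components of $\{f_{1}=\dots=f_{c}=0\}$, and does not vanish on $Z$. Put $J=(g^{\deg I})+I^{\deg g}$. By \eqref{minimal}, the data
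\[
\fa, \qquad \fc_{1}=\fa_{0}, \quad \lambda(\fa)/\lambda(\fa_{0})<\theta_{1}<1, \qquad \fc_{2}=\fa J^{\sigma/\deg J}, \quad \theta_{2}=1+\eta
\]
form a test of level $j$ for every $\eta>0$. A solution $\gamma$ over $E$ satisfies
\[
\beta\ord_{\gamma}I>(1-\theta_{1})\ord_{\gamma}\fa, \qquad
\sigma\min\Bigl(\frac{\ord_{\gamma}I}{\deg I},\frac{\ord_{\gamma}g}{\deg g}\Bigr)<\eta\ord_{\gamma}\fa.
\]
A power of each $f_{a}$ lies in $I$. So if $\eta$ is small enough, every solution has $\ord_{\gamma}f_{a}>2\ord_{\gamma}g$ for all $a$.

Newton's lemma then gives a common zero $\gamma' \in E[[\eps]]^{n}$ of the $f_{a}$ with $\ord(\gamma'-\gamma)>\ord_{\gamma}g$. Hence $g(\gamma') \ne 0$, and $\gamma'$ defines a smooth $E((\eps))$-point of $\PP(Z)$. It lifts to $Y$ and specializes to a point of $Y(E)$.
\end{proof}

\section{Approximate points over two-dimensional local rings} \label{sec:approx}

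In this section we prove Theorem \ref{approx}, and we keep its notation. Here $r$ denotes the relative dimension of $Y$, which we may assume to be positive. A \emph{constant} is a positive integer depending only on $A$, $\pi$ and the $g_{a}$.

\subsection{Rational curves with bounded coefficients}

We use two forms of Hensel's lemma. In both, $R$ is a $\pi$-adically complete $A$-algebra without $\pi$-torsion.

\begin{enumerate}
\item[(H1)] (Elkik \cite[Lemme 1]{Elk73}.) Let $B_{0}$ be an $A$-algebra of finite type, and let $B_{0}[X]/(f)$ be smooth over $B_{0}$ after inverting $\pi$. There is a $c$ such that, for every $B_{0} \to R$ and every $k>2c$, each zero of $f$ in $R/\pi^{k}$ is congruent modulo $\pi^{k-c}$ to a zero in $R$.
\item[(H2)] (Tougeron.) Let $f$ be a square system of polynomials over $R$ with Jacobian determinant $\Delta$ at $0$. If $f(0) \equiv 0 \bmod \pi^{k}\Delta^{2}$ with $k \ge 1$, then $f$ has a zero divisible by $\pi^{k}\Delta$.
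\end{enumerate}

Let $\mathcal{M}$ be the $A[1/\pi]$-scheme of maps $f$ from $\PP^{1}$ to fibers of $Y$ such that $f^{*}T_{Y}$ is ample. Since $H^{1}(f^{*}T_{Y}(-2))=0$, the map $f \mapsto (f(0),f'(0))$ from $\mathcal{M}$ to the relative tangent bundle is smooth.

\begin{Prop} \label{direction}
Over a large field, every nonzero tangent vector to a fiber of $Y$ lifts to $\mathcal{M}$.
\end{Prop}

\begin{proof}
Koll\'ar (\cite[Theorem 1.4]{Kol99}, \cite{Kol04}) proves that over a large field every rational point of a smooth projective separably rationally connected variety is $f(0)$ for a very free curve $f$ defined over that field. Apply this to the blow-up of the fiber at the base point of the vector, and to the point of the exceptional divisor given by its direction. Since the field is large, we can deform $f$ with $f(0)$ fixed until it is transversal to the exceptional divisor at $0$. Its image in the fiber is very free, and rescaling the parameter gives the required derivative.
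\end{proof}

For each standard affine chart of $\PP^{m}$, cover the locus in $\mathcal{M}$ where $f(0)$ lies in that chart by countably many affine open subsets $\mathcal{M}_{\alpha}$. Fix a closed embedding of each in an affine space over $A[1/\pi]$. On $\mathcal{M}_{\alpha}$ we can write $f(u)=(a_{1}(u),\dots,a_{m}(u))/a_{0}(u)$ with polynomials $a_{l}$ and $a_{0}(0)=1$. We include the coefficients of the $a_{l}$ among the coordinates.

\begin{Prop} \label{uniform}
For each constant $c$ there are a constant $c'$ and finitely many indices $\alpha$ with the following property. Let $\cO$ be a henselian discrete valuation ring over $A$ in which $\pi$ is a nonzero non-unit. Let $y \in Y(\cO[1/\pi])$ have integral coordinates in a standard chart. Let $\xi$ be a tangent vector at $y$ whose coordinates lie in $\pi^{-c}\cO$ but not all in $\pi\cO$. Then $(y,\xi)$ lifts to a point with coordinates in $\pi^{-c'}\cO$ of one of these $\mathcal{M}_{\alpha}$, belonging to the same chart.
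\end{Prop}

\begin{proof}
We may fix the chart. If the statement fails, then for each $\nu$ there is a counterexample $(\cO_{\nu},y_{\nu},\xi_{\nu})$ for $c'=\nu$ and the first $\nu$ indices. Let $\cO^{*}$ be a nonprincipal ultraproduct of the $\cO_{\nu}$. It is a henselian valuation ring, and so is $\cO^{*}[1/\pi]$. The residue field of the latter is the fraction field of $\cO^{*}/\bigcap_{k}\pi^{k}\cO^{*}$. This quotient is a henselian valuation ring and not a field, so the residue field is large.

The pairs $(y_{\nu},\xi_{\nu})$ define a nowhere zero tangent vector over $\cO^{*}[1/\pi]$. By Proposition \ref{direction} and smoothness, it lifts to $\mathcal{M}(\cO^{*}[1/\pi])$. The ring is local, so the lift lies in one $\mathcal{M}_{\alpha}$. Its coordinates lie in $\pi^{-k}\cO^{*}$ for some $k$. By \L o\'s's theorem, such lifts exist for infinitely many $\nu$, a contradiction.
\end{proof}

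\subsection{Local points}

Fix a constant $c$ such that, on each standard chart, (H1) holds for the equations $g_{a}$, and $\pi^{c}$ lies in the ideal generated by these equations and their Jacobian minors of size $m-r$. Let $N$ be large compared with $c$ and with the constants introduced below. Put $k_{0}=N-c$.

Let $s$ be as in the theorem. By \cite{Lip78}, there is a projective resolution $S \to \Spec A$ on which $s$ defines a morphism to $\PP^{m}$, and whose reduced closed fiber is a strict normal crossing divisor $E=\bigcup_{v}E_{v}$. Here $v$ also denotes the valuation along $E_{v}$. We use the following rings.
\begin{itemize}
\item For a nonempty affine open $U \subset E_{v}$ meeting no other component of $\{\pi=0\}$, let $R_{U}$ be the ring of functions on $U$ of the formal completion of $S$ along $E$. It is a $\pi$-adically complete domain. The direct limit over $U$ is a henselian discrete valuation ring $\cO_{v}$.
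\item For a closed point $P \in E$, let $R_{P}$ be the completed local ring of $S$. It is factorial.
\item A \emph{branch} is a pair $\wp=(P,v)$ with $P \in E_{v}$. Let $R_{\wp}$ be the completion of the localization of $R_{P}$ at $E_{v}$. It is a discrete valuation ring containing $R_{P}$ and $\cO_{v}$.
\end{itemize}
All these valuations are normalized by $\ord \pi=1$.

By (H1) there are points $y_{v} \in Y(R_{U_{v}}[1/\pi])$, for small $U_{v} \subset E_{v}$, and $y_{P} \in Y(R_{P}[1/\pi])$, all congruent to $s$ modulo $\pi^{k_{0}}$ as points of $\PP^{m}$.

At each $v$, the point $s$ is integral in some standard chart, and some Jacobian minor has order at most $c$ at $s$. This selects an ordering of the homogeneous coordinates and $m-r$ of the equations. Approximate these finitely many choices simultaneously by matrices over $K$. We get affine coordinates $(z,w) \in \Aff^{r} \times \Aff^{m-r}$ on $\PP^{m}_{K}$, and a system $G(z,w)$ of $m-r$ polynomials vanishing on $Y_{K}$, such that at every $v$:
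\begin{itemize}
\item the change of homogeneous coordinates is integral and unimodular;
\item the coefficients of $G$ and the coordinates of $s$ are integral;
\item $\det(\partial G/\partial w)$ has order at most $c$ at $s$.
\end{itemize}

Call a zero of $G$ over a valued extension of $(K,v)$ \emph{near} if it differs from $s$ by a vector of order greater than $c$. For two near zeros $(z,w)$ and $(z',w')$, subtracting the equations gives $B_{1}(z-z')+B_{2}(w-w')=0$, with integral matrices and $\ord \det B_{2} \le c$. Hence
\begin{equation} \label{near}
\ord(w-w') \ge \ord(z-z')-c.
\end{equation}
In particular, a near zero is determined by $z$.

Let $e_{1},\dots,e_{r}$ be the standard basis. The tangent vector at $y_{v}$ with $dz=e_{l}$ has order between $-c$ and $0$. Proposition \ref{uniform} lifts it to a curve $f_{v,l}$ with coordinates in $\pi^{-c'}\cO_{v}$. Shrink $U_{v}$ so that all these data are defined over $R_{U_{v}}$, the change of coordinates is invertible there, and $\det(\partial G/\partial w)(y_{v})$ divides $\pi^{c}$ there. Let $\Sigma$ be the finite set $E \setminus \bigcup U_{v}$. For $P \in U_{v}$, we now take $y_{P}$ to be the image of $y_{v}$.

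\begin{Prop} \label{shift}
Let $(R,y)$ be $(R_{P},y_{P})$, or $(R_{U},y_{v})$ with $U \subset U_{v}$. There is a $\mu \in R$, of order zero along the components of $E$, with the following property. For every $\varphi \in \pi^{3c+1}\mu R^{r}$ there is a point $y(\varphi) \in Y(\Frac R)$, near along these components, whose $z$-coordinate is $z(y)+\varphi$. Unless $R=R_{P}$ with $P \in \Sigma$, we may take $\mu=1$, and $y(\varphi)$ then has coordinates in $R$.
\end{Prop}

\begin{proof}
Translate $G$ so that $y$ is the origin. If $R=R_{P}$ with $P \in \Sigma$, clear denominators by an element prime to the branches. Let $\Delta \in R$ be the resulting Jacobian determinant in $w$ at the origin. We can choose $\mu$ as stated so that $\Delta^{2}$ divides $\pi^{2c}\mu$.

Apply (H2) over the $\pi$-adic completion $R\langle T \rangle$ of $R[T]$, with $z=T\varphi$. We get a solution $w$ divisible by $\pi^{c+1}\Delta$. It vanishes at $T=0$ by \eqref{near}. The scheme $\{G=0\}$ is smooth of dimension $r$ at $y$, so its only component through $y$ lies in $Y_{K}$. As $R\langle T \rangle$ is a domain, the solution lies on $Y$. Put $T=1$.
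\end{proof}

We write $\mu_{P}$ for the element belonging to $R_{P}$.

\subsection{Patching}

For each $v$ and each $l=1,\dots,r$, choose a finite set $\Sigma_{v,l} \subset U_{v}$ of closed points, all these sets being disjoint. For $P \in \Sigma_{v,l}$, let $\tau_{P} \in R_{P}$ lift a uniformizer of $E_{v}$ at $P$. Put $\Sigma'=\Sigma \cup \bigcup \Sigma_{v,l}$ and $R_{v}=R_{U_{v} \setminus \Sigma'}$. For $P \in \Sigma'$, let $\mu_{P,l}=\tau_{P}^{-1}$ if $P$ lies in some $\Sigma_{v,l}$, and $\mu_{P,l}=\mu_{P}$ otherwise. From now on, $P$ runs over $\Sigma'$ and $\wp$ over the branches at these points.

\begin{Prop} \label{linear}
If the sets $\Sigma_{v,l}$ are large enough, then for each $l$ the difference map
\[
\bigoplus_{v}R_{v} \oplus \bigoplus_{P}\mu_{P,l}R_{P} \to \bigoplus_{\wp}R_{\wp}/\pi
\]
is surjective.
\end{Prop}

\begin{proof}
Let $D$ be the exceptional part of the divisor of $\pi$. It is a projective curve with support $E$ and no embedded points. The elements $\mu_{P,l}$ generate an invertible fractional ideal $\mathcal{L}_{l}$ on $D$, trivial outside $\Sigma'$. Restricting to $D \setminus \Sigma'$ and taking principal parts identifies the cokernel of the map with $H^{1}(D,\mathcal{L}_{l})$.

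The sheaf $\cO_{D}$ has a fixed filtration whose quotients are line bundles on the $E_{v}$. The degree of $\mathcal{L}_{l}$ on $E_{v}$ tends to infinity with $\#\Sigma_{v,l}$. So this group vanishes when the sets are large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Fix sets as in Proposition \ref{linear}. We first record two estimates for the finitely many $\mathcal{M}_{\alpha}$ in use, at points with coordinates of order at least $-c'$.

The map $f \mapsto f(0)$ is smooth. Apply (H1) to it, with coordinates scaled by $\pi^{c'}$, and use \eqref{near}. This gives a constant $c_{1}$ with the following property. Let $P \in U_{v}$ and $k \ge k_{0}$. Let $\varphi,\varphi' \in \pi^{k_{0}}R_{P}^{r}$ be congruent modulo $\pi^{k}$. Then a curve $f$ over $R_{P}[1/\pi]$ with $f(0)=y_{P}(\varphi)$ is congruent modulo $\pi^{k-c_{1}}$ to a curve $\tilde{f}$ with $\tilde{f}(0)=y_{P}(\varphi')$.

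Next, over $\Frac R_{\wp}$ write
\[
z(f(u))=z(f(0))+u\,\zeta(f,u).
\]
The function $\zeta$ is a quotient of polynomials in $u$ and the coefficients of $f$. These polynomials have integral coefficients and degree at most two in the coefficients of $f$. The denominator is a unit when $f(0)$ is near and $\ord u \ge k_{0}$. In this range there is therefore a constant $c_{2}$ such that changing $(f,u)$ by terms of order at least $k$ changes $\zeta$ by a term of order at least $k-c_{2}$. Also $f(u)$ is near, since $k_{0}$ is large. By construction, $\zeta(f_{v,l},0)=e_{l}$.

A \emph{configuration} consists of the following data:
\begin{itemize}
\item vectors $\varphi_{v} \in \pi^{k_{0}}R_{v}^{r}$ and $\varphi_{P} \in \pi^{k_{0}}\mu_{P}R_{P}^{r}$;
\item for $P \in \Sigma_{v,l}$, an element $u_{P} \in \pi^{k_{0}}\tau_{P}^{-1}R_{P}$, and a curve $f_{P} \equiv f_{v,l} \bmod \pi^{k_{0}-c_{1}}R_{P}$ with $f_{P}(0)=y_{P}(\varphi_{P})$.
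\end{itemize}
It determines points of $Y$ over $\Frac R_{v}$ and $\Frac R_{P}$, namely
\[
x_{v}=y_{v}(\varphi_{v}), \qquad
x_{P}=\begin{cases} y_{P}(\varphi_{P}) & \text{if } P \in \Sigma, \\ f_{P}(u_{P}) & \text{otherwise.} \end{cases}
\]
These points are near at every branch, because $\tau_{P}$ is a unit in $R_{\wp}$. The \emph{error} at $\wp=(P,v)$ is $z(x_{v})-z(x_{P})$. If all $\varphi_{v},\varphi_{P},u_{P}$ are zero and $f_{P}=f_{v,l}$, then all errors have order at least $k_{0}$.

Suppose that all errors have order at least $k \ge k_{0}$. Divide them by $\pi^{k}$ and apply Proposition \ref{linear} to each coordinate. We get corrections whose $l$-th coordinates lie in $\pi^{k}R_{v}$ and $\pi^{k}\mu_{P,l}R_{P}$, and which cancel the errors modulo $\pi^{k+1}$. Add them to $\varphi_{v}$ and $\varphi_{P}$, except that for $P \in \Sigma_{v,l}$ the $l$-th coordinate is added to $u_{P}$. Then adjust $f_{P}$ by the first estimate.

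Write $(f,u)$ and $(\tilde{f},\tilde{u})$ for the old and new values at $P \in \Sigma_{v,l}$. We have
\[
\tilde{u}\,\zeta(\tilde{f},\tilde{u})-u\,\zeta(f,u)-(\tilde{u}-u)e_{l}
=(\tilde{u}-u)\bigl(\zeta(\tilde{f},\tilde{u})-e_{l}\bigr)+u\bigl(\zeta(\tilde{f},\tilde{u})-\zeta(f,u)\bigr).
\]
Both terms on the right have order at least $k+k_{0}-c_{1}-c_{2} \ge k+1$. So the new errors have order at least $k+1$.

Repeating this step gives a $\pi$-adically convergent sequence of configurations. In the limit all errors vanish. Hence $x_{v}=x_{P}$ at every branch, by \eqref{near}.

It remains to descend these points to $K$. Fix one of the coordinates $(z,w)$, with values $a_{v} \in R_{v}$ and $a_{P} \in \Frac R_{P}$. Since $a_{P}$ is integral at the branches, it has a denominator $\nu_{P}$ prime to them. The ring $R_{P}/\nu_{P}$ is finite over $A$ and has dimension at most one, so it is killed by a nonzero element of $A$. Thus there is a nonzero $b \in A$ with $ba_{P} \in R_{P}$ for all $P$. The elements $ba_{v}$ and $ba_{P}$ glue to a function on the formal completion of $S$ along $E$. By the theorem on formal functions, this function lies in $A$. So all coordinates come from $K$, and they define a point of $Y(K)$.
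\end{proof}

\section{Zeros of forms} \label{sec:main}

\subsection{Approximation of the coefficients}

\begin{Prop} \label{weierstrass}
Let $A$ be a complete normal two-dimensional local domain of characteristic $p>0$, with fraction field $K$ and with residue field $k$ of dimension $i$. Let $T$ be a smooth affine $\Z$-scheme with fixed coordinates. Let $t_{0} \in T(K)$ and $0 \ne b \in A$. Then there is a point $t \in T(K)$, defined over a subfield of type $i+1$, such that the coordinates of $t-t_{0}$ lie in $bA$.
\end{Prop}

\begin{proof}
By the Cohen--Gabber theorem \cite[Th\'eor\`eme 7.1]{GO08}, the ring $A$ is finite over some $A_{0}=k[[x,y]]$ with $K$ separable over $K_{0}=\Frac A_{0}$. Write $K=K_{0}(\theta)$.

Take \'etale coordinates on $T$ near $t_{0}$, and write their values at $t_{0}$ as polynomials in $\theta$ over $K_{0}$. Let $a \in K_{0}^{e}$ list the coefficients of these polynomials and of the minimal polynomial of $\theta$. Letting these coefficients vary gives an \'etale scheme $T'$ over $\Aff^{e}_{\Z}$, a morphism $T' \to T$, and a point of $T'(K)$ lying over both $a$ and $t_{0}$.

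Every nonzero element of $A$ divides a nonzero element of $A_{0}$. So by (H2) there is a nonzero $q \in A_{0}$ such that each $a' \in a+qA_{0}^{e}$ lifts to a point of $T'(K)$ whose image $t$ is congruent to $t_{0}$ modulo $bA$. Let $q_{1} \in A_{0}$ be a common denominator for $a$.

After replacing $x$ by a suitable $x+y^{l}$, we may assume that $x$ does not divide $qq_{1}$. By Weierstrass preparation, we may then assume that $q$ and $q_{1}$ are distinguished polynomials in $k[[x]][y]$. Weierstrass division of $q_{1}a$ by $qq_{1}$ gives an $a' \in a+qA_{0}^{e}$ with entries in $k((x))(y)$.

The resulting point $t$ is defined over a finite separable extension $E \subset K$ of $k((x))(y)$. The field of constants of $E$ is isomorphic to $k'((x'))$ with $k'/k$ finite, and $E$ is regular over it. By Proposition \ref{type}, the fields $k'$, $k'((x'))$ and $E$ are of types $i-1$, $i$ and $i+1$.
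\end{proof}

\subsection{Main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Setting extra variables to zero, we may assume that there are $n=rd^{i+2}+1$ of them. Let $\mathcal{H}$ be the affine space over $\Z$ of $r$-tuples of forms of degree $d$ in $n$ variables. Let $\mathcal{X} \subset \PP^{n-1}_{\mathcal{H}}$ be the universal zero locus.

Consider an integral closed subscheme of $\mathcal{H}$ dominating $\Spec \Z$. Apply Proposition \ref{center} with $j=i+1$ at its generic point. Separable rational connectedness is an open condition in smooth projective families (\cite[IV.3.11]{Kol96}). So over a dense affine open subset $T$, smooth over $\Z$, we get a smooth projective family $\mathcal{Y} \to T$ with separably rationally connected fibers, with $(i+1)$-soluble generic fiber, and with a $T$-morphism to $\mathcal{X}_{T}$.

By noetherian induction, finitely many such $T$ cover $\mathcal{H}$ outside finitely many fibers over $\Spec \Z$. Let $p_{0}(d,r,i)$ exceed the characteristics of these fibers.

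Now let $A$ be as in the theorem. We may replace $A$ by its normalization. By Artin approximation for excellent henselian local rings \cite{Pope86}, we may also replace it by its completion. Put $K=\Frac A$. The given forms define a point $t_{0} \in T(K)$ for one of the above $T$. Choose a nonzero non-unit $\pi \in A$ with $t_{0} \in T(A[1/\pi])$.

Fix equations for $\mathcal{Y} \subset \PP^{m}_{T}$. Specialize them at $t_{0}$ and clear denominators by a power of $\pi$, to get forms $g_{a}$ over $A$. Let $N$ be given by Theorem \ref{approx}. By Proposition \ref{weierstrass}, there is a point $t \in T(K)$, defined over a subfield of type $i+1$, at which the same equations with the same scaling are congruent to the $g_{a}$ modulo $\pi^{N}A$.

By the definition of type, $\mathcal{Y}_{t}$ has a $K$-point. Represent it by a nonzero $s \in A^{m+1}$. Then $g_{a}(s) \in \pi^{N}(s_{0},\dots,s_{m})^{\deg g_{a}}$ for all $a$. Theorem \ref{approx} gives a $K$-point of $\mathcal{Y}_{t_{0}}$, and its image in $\mathcal{X}_{t_{0}}$ is the required zero.
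\end{proof}

\end{document}
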